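\documentclass[12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\m}{\mathbb}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\stab}{stab}

\begin{document}

\title{Stabilizers of prime ideals in Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the prime ideals of the completed group algebra $kG$ of an arbitrary compact $p$-adic Lie group over a field of characteristic $p$. Every prime is induced from one which, modulo a closed normal subgroup, is controlled by the FC-centre. This is the analogue of Roseblade's theorem on polycyclic groups, and it answers a question of Ardakov and Brown for prime ideals in characteristic $p$. If $G$ is uniform, it follows that every prime of $kG$ is completely prime. If $G$ is torsion-free with simple Lie algebra, it follows that every nonzero ideal of $kG$, and of $\m Q_p\otimes\m Z_p[[G]]$, has finite codimension. The proof has parallels with the stabilizer argument behind Freitag's indecomposability theorem for differential algebraic groups.
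\end{abstract}

\maketitle

A theorem of Roseblade \cite{Roseblade}, which builds on work of Zalesskii, says that up to finite index the prime ideals in the group algebra of a polycyclic group come from normal subgroups and from commutative algebra. The $p$-adic counterpart of such a group algebra is the Iwasawa algebra of a compact $p$-adic Lie group $G$. Its modules include the duals of Selmer groups and of admissible representations, but its two-sided ideals have been hard to determine. Ardakov and Brown \cite[Question G]{AB} asked whether there is any source of ideals besides closed normal subgroups and central elements. Over a field $k$ of characteristic $p$, and for uniform $G$, the expected answer is that a prime of $kG$ containing no $g-1$ with $g\neq 1$ is generated by its intersection with the Iwasawa algebra of the centre.

Venjakob \cite{Venjakob} treated the nonabelian groups $\m Z_p\rtimes\m Z_p$. Ardakov, Wei and Zhang \cite{AWZ} treated open torsion-free subgroups of $SL_2(\m Z_p)$, by showing that there are no nontrivial reflexive ideals. The closest earlier result is the theorem of Ardakov \cite{Ardakov}, which gives the expected answer for nilpotent $p$-valuable groups. Woods \cite{Woods} studied virtually nilpotent groups, and Jones \cite{Jones} obtained control theorems for abelian-by-procyclic groups. As far as we know, the question has remained open for general soluble groups and for simple Lie algebras of dimension greater than three. In characteristic zero, Ardakov and Wadsley \cite{AW} proved that Verma modules are faithful, and Mann \cite{Mann} used highest weight modules to show that nonzero ideals have finite codimension in type $A$.

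We prove the analogue of Roseblade's theorem for every compact $p$-adic Lie group, every prime $p$ and every field of characteristic $p$ (Theorem \ref{main}). It gives the expected answer for all $p$-valuable groups (Corollary \ref{sound}) and a list of the primes when $G$ is uniform (Theorem \ref{uniform}). When the Lie algebra is simple and $G$ has no nontrivial finite normal subgroup, it shows that every nonzero ideal has finite codimension, in characteristic zero as well as in characteristic $p$ (Theorems \ref{simple} and \ref{charzero}).

The proof shares its use of stabilizers with Freitag's indecomposability theorem \cite{Freitag}, itself a descendant of the theorems of Zilber and Berline--Lascar. Freitag works with the stabilizer of a prime differential ideal and calculates only with the leading term of a dimension polynomial. Finitely many terms of an independent sequence show that a given set lies in the stabilizer up to an error of smaller dimension, and a connectedness hypothesis removes the error. He applies this to translates of conjugacy classes and the group which they generate. We quote no theorem from \cite{Freitag}, but our argument has analogous steps. A prime $P$ of $kG$ has a stabilizer in the dual of $kG$. We filter $kG/P$ by means of the group $A$ generated by certain translated conjugacy classes, and calculate at one top-dimensional component of the resulting characteristic variety. Frobenius powers supply the independent sequence, and primeness removes the error.

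Several tools come from elsewhere. The action of locally constant functions, the controller subgroup, and the reduction to non-splitting primes are due to Ardakov \cite{Controller,Ardakov}. Comparing an ideal with its images under high $p$-th powers of an automorphism is the method of Chai's rigidity theorem \cite{Chai}, and it is combined with Moore determinants in \cite{AWZ,Ardakov}. The argument in \cite{Ardakov} requires an automorphism which is trivial modulo the centre. Filtering by $A$ is what allows us to use arbitrary inner automorphisms.

Section 1 collects background. Section 2 contains the results on stabilizers and the leading term calculation, and Section 3 proves the main theorem. Sections 4 and 5 give the applications to uniform groups and to groups with simple Lie algebra. Section 6 describes what is left open in characteristic zero.

\section{Definitions and notation}

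Throughout, $k$ is a field of characteristic $p$ and $G$ is a compact $p$-adic Lie group with $\m Q_p$-Lie algebra $\mf g$. Ideals are two-sided unless we say otherwise, and $q$ always denotes a power of $p$. General references are \cite{DDMS,Lazard,AB}.

The \emph{Iwasawa algebra} is $kG=\varprojlim k[G/U]$, where $U$ runs over the open normal subgroups. It is left and right Noetherian, and its one-sided ideals are closed. It is the dual of the algebra $C(G)$ of locally constant functions $G\to k$, and taking annihilators matches closed subspaces of $kG$ with subspaces of $C(G)$. For a closed subgroup $N$, the inclusion $kN\subseteq kG$ is dual to restriction of functions. We write $f\mapsto\varphi\star f$ for the transpose of multiplication by $\varphi\in C(G)$. This is the continuous linear operator with $\varphi\star x=\varphi(x)x$ for $x\in G$. If $\varphi$ is constant on each coset $Nx$, then
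\begin{equation}\label{linear}
\varphi\star(af)=a(\varphi\star f)\qquad(a\in kN,\ f\in kG).
\end{equation}

The \emph{FC-centre} of $G$ is the group of elements with finitely many conjugates. It is the kernel of the adjoint action on $\mf g$.

\begin{defn}
Let $P$ be an ideal of $kG$. A closed subgroup $N$ \emph{controls} $P$ if $P=(P\cap kN)kG$. We define closed normal subgroups
\begin{align*}
P^\dagger&=\{x\in G: x-1\in P\},\\
D(P)&=\{x\in G:(\Ad_x-1)\mf g\subseteq\Lie(P^\dagger)\}.
\end{align*}
Thus $D(P)/P^\dagger$ is the FC-centre of $G/P^\dagger$. We call $P$ \emph{faithful} if $P^\dagger=1$, and \emph{standard} if $D(P)$ controls $P$.
\end{defn}

The group $G$ has an open normal uniform subgroup $H$. We have $H=\exp\mf h$ for a $G$-stable Lie lattice $\mf h\subseteq\mf g$. The subgroups $H_n=\exp(p^n\mf h)$ are uniform and normal in $G$, and $H_n$ consists of the $p^n$-th powers in $H$. Multiplication in $H$ is given by the Campbell--Hausdorff series. Its term of degree $n$ is a combination of iterated brackets with coefficients in $p^{-(n-1)}\m Z_p$.

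If $\Lambda\subseteq\mf h$ is a $\m Z_p$-submodule with $[\Lambda,\Lambda]\subseteq p^2\Lambda$, then $\exp\Lambda$ is a uniform subgroup. For any uniform group $A=\exp\Lambda$, the powers of the augmentation ideal $J$ of $kA$ define the topology of $kA$. If $v_1,\dots,v_d$ is a basis of $\Lambda$, the elements $b_i=\exp(v_i)-1$ generate $J$ on either side, and
$$\gr kA=\bigoplus_n J^n/J^{n+1}=k[X_1,\dots,X_d]$$
is the polynomial ring on their classes. The class of $\exp(\sum\lambda_iv_i)-1$ in $J/J^2$ is $\sum\lambda_iX_i$, so $\Lambda/p\Lambda$ is the space of linear forms with coefficients in $\m F_p$. In particular $kA$ is a domain.

If $G_1$ is open in $G$ and $P_1$ is an ideal of $kG_1$, the \emph{induced ideal} is
$$\Ind P_1=\bigcap_{g\in G}g(P_1kG)g^{-1}.$$
For $H$ open and normal, $kG$ is a crossed product of $kH$ by the finite group $G/H$. So the following theorem of Lorenz and Passman applies.

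\begin{thm}[{\cite{LP}, \cite[\S14]{Passman}}]\label{LPthm}
Let $H$ be an open normal subgroup of $G$.
\begin{enumerate}
\item If $P$ is a prime of $kG$, the minimal primes over $P\cap kH$ form a single finite $G$-orbit, and their intersection is $P\cap kH$.
\item Let $Q$ be a prime of $kH$ and let $G_1=\{g\in G:gQg^{-1}=Q\}$. Induction is a bijection from the primes $P_1$ of $kG_1$ with $P_1\cap kH=Q$ to the primes $P$ of $kG$ with $P\cap kH=\bigcap_g gQg^{-1}$.
\end{enumerate}
\end{thm}

We also use Moore's identity: the determinant of $(X_i^{p^{j-1}})_{1\le i,j\le e}$ is a product of nonzero linear forms in $X_1,\dots,X_e$ with coefficients in $\m F_p$.

\section{Stabilizers and characteristic varieties}

\begin{defn}
The \emph{stabilizer} of an ideal $P$ of $kG$ is
$$\stab_G(P)=\{\varphi\in C(G):\varphi\star P\subseteq P\}.$$
\end{defn}

When $G=\m Z_p^d$, the ring $kG$ is the coordinate ring of a formal torus, and $\stab_G(P)$ is the algebra of invariant differential operators preserving the subscheme defined by $P$. The next lemma takes the place of the definability of stabilizers. It is due to Ardakov \cite{Controller}; the two-sided case has a short proof.

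\begin{lem}\label{stab}
There is a closed normal subgroup $P^\chi$ of $G$ with $\stab_G(P)=C(G/P^\chi)$. A closed subgroup controls $P$ if and only if it contains $P^\chi$.
\end{lem}

\begin{proof}
The set $S=\stab_G(P)$ is a subalgebra of $C(G)$. It is stable under left and right translation because $P$ is two-sided. Hence
$$N=\{x\in G:\varphi(xy)=\varphi(y)\text{ for all }\varphi\in S,\ y\in G\}$$
is a closed normal subgroup, and $S$ separates the points of $G/N$. By interpolation, $S$ contains the characteristic functions of the level sets of its elements. By compactness, $S=C(G/N)$. Put $P^\chi=N$.

If $N'$ controls $P$, then by \eqref{linear} every locally constant function which is constant on the cosets $N'x$ lies in $S$. So $N\subseteq N'$.

It remains to show that $N$ controls $P$. Let $\theta\in C(G)$ annihilate $(P\cap kN)kG$; we must show that $\theta\in P^\perp$. The restrictions to $N$ of the functions in $P^\perp$ form a space whose annihilator is $P\cap kN$, so this space is $(P\cap kN)^\perp$. For each $x\in G$ it therefore contains $n\mapsto\theta(nx)$. Translating, we find $\theta_x\in P^\perp$ which agrees with $\theta$ on $Nx$, and hence on the preimage of a neighbourhood of $Nx$ in $G/N$. Thus $\theta=\sum_j\varphi_j\theta_{x_j}$, where the $\varphi_j$ are the characteristic functions of a finite clopen partition of $G/N$. Since $SP^\perp\subseteq P^\perp$, we get $\theta\in P^\perp$.
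\end{proof}

For the rest of this section, fix an open normal uniform subgroup $U=\exp\mf u$ of $G$ and a nonzero $G$-stable $\m Z_p$-submodule $\Lambda\subseteq\mf u$ with
\begin{equation}\label{small}
[\mf u,\Lambda]\subseteq p^2\Lambda.
\end{equation}
Then $A=\exp\Lambda$ is uniform and normal in $G$. It need not be open. We use the notation $J$, $v_i$, $b_i$ and $k[X]=\gr kA$ of Section 1, and put
$$R=kU,\qquad I=JR=RJ.$$
Graded rings and modules are taken for the $I$-adic filtration unless we say otherwise.

\begin{lem}\label{AR}
The image of $k[X]$ in $\gr R$ is central, and $\gr R$ is Noetherian. If $E'\subseteq E$ are finitely generated left $R$-modules, then $\bigcap_nI^nE=0$, and there is $C$ such that $E'\cap I^{n+C}E\subseteq I^nE'$ for all $n$.
\end{lem}

\begin{proof}
By \eqref{small}, $U$ acts trivially on $\Lambda/p\Lambda$. So $xb_i-b_ix\in I^2$ for $x\in U$, and by continuity for $x\in R$. The ring $\gr R$ is generated by $R/I$ and the images of the $X_i$, so it is a quotient of the polynomial ring $(R/I)[X]$. This proves the first sentence.

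The ideals $I^n$ tend to zero in $R$, and submodules of $R^r$ are closed, so $\bigcap_nI^nE=0$. Give $E'$ the filtration induced from $E$. Its graded module lies in $\gr E$, so it is generated by the classes of finitely many $e_j\in E'$, of degrees at most $C$, say. Successive approximation writes each element of $E'\cap I^{n+C}E$ as $\sum a_je_j$ with $a_j\in I^n$.
\end{proof}

Next we calculate the leading term of conjugation by an element close to the identity.

\begin{lem}\label{conj}
Let $N$ be a closed subgroup of $G$, and let $u\in\mf u$ satisfy $\Ad_xu-u\in\Lambda$ for all $x\in N$. Define $\psi_1,\dots,\psi_d\in C(N)$ by
$$\Ad_xu-u\equiv\sum_i\psi_i(x)v_i\pmod{p\Lambda}.$$
Then for every $q$ and every $f\in kN$, the element $h=\exp(qu)$ satisfies
$$h^{-1}fh-f\equiv\sum_{i=1}^db_i^q\,(\psi_i\star f)\pmod{J^{2q}kG}.$$
\end{lem}

\begin{proof}
Both sides are continuous and linear in $f$, and $J^{2q}kG$ is closed. So we may take $f=x\in N$. Put $y=qu$ and $\eta=q(\Ad_xu-u)\in q\Lambda$. Then $h^{-1}xh=cx$, where
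$$c=h^{-1}(xhx^{-1})=\exp(-y)\exp(y+\eta).$$
An iterated bracket of length $n\ge2$ in $-y$ and $y+\eta$ has innermost bracket $0$ or $\pm[y,\eta]$. By \eqref{small} it lies in $p^{2(n-1)}q\Lambda$. The Campbell--Hausdorff formula now gives $\log c\equiv\eta\pmod{pq\Lambda}$.

Thus $c$ lies in the uniform group $\exp(q\Lambda)$. The augmentation ideal $J'$ of this group is generated by the elements $\exp(qv_i)-1=b_i^q$, so $J'\subseteq J^q$. We have $c-1\equiv\sum_i\psi_i(x)b_i^q$ modulo $(J')^2\subseteq J^{2q}$. Multiply on the right by $x$.
\end{proof}

Now fix a prime $P$ of $kG$ \emph{such that $P\cap R$ is also prime}, and put
$$M=kG/P,\qquad M_0=R/(P\cap R)\subseteq M.$$
Both are finitely generated left $R$-modules, and we give each its own $I$-adic filtration. Note that $I^nM=J^nM$ is an ideal of $M$. For $m\in M$ let $\nu(m)=\sup\{n:m\in I^nM\}$.

\begin{defn}
Let $\mf a$ be the kernel of $k[X]\to\gr M_0$. The \emph{characteristic variety} of $P$ along $A$ is the zero set of $\mf a$. Its dimension is the \emph{type} $\tau_A(P)$.
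\end{defn}

The ideal $\mf a$ is homogeneous. It annihilates $\gr M$, because $M$ is an $M_0$-module. When $A$ is open, $\tau_A(P)$ is the degree of the Hilbert--Samuel polynomial of $M_0$, so it is the counterpart of differential type.

\begin{lem}\label{zero}
If $\tau_A(P)=0$, then $\Lambda\subseteq\Lie(P^\dagger)$.
\end{lem}

\begin{proof}
The ideal $\mf a$ contains all monomials of some degree $n$. Then $I^nM_0=I^{n+1}M_0$, so $I^nM_0=0$ by Lemma \ref{AR}. For $q\ge n$ and $a\in A$ we get $a^q-1=(a-1)^q\in P$.
\end{proof}

To work at one component of the characteristic variety, we modify $\nu$ so that it disregards the zero set of a polynomial $s$. This is an elementary form of microlocalization; compare \cite{AWZ}. Part (3) below says that no element of $M$ is lost in the process. It plays the role that strong connectedness plays in \cite{Freitag}.

\begin{lem}\label{local}
Let $s\in k[X]$ be homogeneous of degree $\delta$, with no power of $s$ in $\mf a$. Let $t\in J^\delta$ represent $s$. For $m\in M$, let $w(m)\in\m N\cup\{\infty\}$ be the limit of the nondecreasing sequence $\nu(t^nm)-n\delta$.
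\begin{enumerate}
\item We have $w\ge\nu$, $w(m+m')\ge\min\{w(m),w(m')\}$ and $w(tm)=w(m)+\delta$.
\item If $a\in R$ and $aI^nM\subseteq I^{n+j}M$ for all $n$, then $w(am)\ge w(m)+j$.
\item If $m\ne0$, then $w(m)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate. Since $s$ is central in $\gr R$, the operator $\ad t$ maps $I^n$ into $I^{n+\delta+1}$. In characteristic $p$ it follows that
$$t^qa-at^q=(\ad t)^q(a)\in I^{q(\delta+1)}.$$
For $a$ as in (2), this gives
$$\nu(t^qam)-q\delta\ge\min\{\nu(t^qm)-q\delta+j,\ q\}.$$
Let $q\to\infty$ to obtain (2).

For (3), let $K=\{m\in M:w(m)=\infty\}$. This is a right ideal of $M$, and by (2) it is a left $M_0$-module. So $B=\{a\in M_0:aK=0\}$ is an ideal of $M_0$.

Suppose that $B=0$. Choose generators $y_1,\dots,y_r$ of the right ideal $K$. Then $a\mapsto(ay_1,\dots,ay_r)$ embeds the left $R$-module $M_0$ in $M^r$. Let $C$ be the constant of Lemma \ref{AR} for this embedding. As $w(y_j)=\infty$, for large $n$ we have $t^ny_j\in I^{n\delta+C+1}M$ for all $j$. Hence the image of $t^n$ in $M_0$ lies in $I^{n\delta+1}M_0$. This says that $s^n\in\mf a$, a contradiction.

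So $B\ne0$. It has finitely many $G$-conjugates, and their intersection $B'$ is nonzero because $M_0$ is prime. Then $MB'=B'M$ is a nonzero ideal of $M$ with $MB'K=0$. Since $M$ is prime, $K=0$.
\end{proof}

\begin{prop}\label{key}
Suppose that $\tau_A(P)>0$. Then $\Lambda$ has a basis $v_1,\dots,v_d$ with the following property. If $F_1,\dots,F_d\in M$ and
\begin{equation}\label{relation}
\sum_{i=1}^db_i^qF_i\in J^{2q}M\quad\text{for all }q,
\end{equation}
then $F_1=0$.
\end{prop}

\begin{proof}
Let $\mf q$ be a minimal prime over $\mf a$ of dimension $\tau_A(P)$. It does not contain every linear form. Choose the basis of $\Lambda$ so that $X_{e+1},\dots,X_d$ span the space of linear forms over $\m F_p$ which lie in $\mf q$. Then $e\ge1$, and by Moore's identity
$$\mu=\det\bigl(X_i^{p^{j-1}}\bigr)_{1\le i,j\le e}\notin\mf q.$$
The minimal primes over $\mf a$ are homogeneous. So there is a homogeneous multiple $s$ of $\mu$ which lies outside $\mf q$ and inside every other minimal prime over $\mf a$. No power of $s$ lies in $\mf a$. Let $\delta$, $t$ and $w$ be as in Lemma \ref{local}.

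We first dispose of the terms with $i>e$. For these $i$, the polynomial $sX_i$ lies in the radical of $\mf a$. Choose $c\ge1$ with $(sX_i)^c\in\mf a$ for all $i>e$. Then $t^cb_i^c$ maps $I^nM$ into $I^{n+c\delta+c+1}M$. By parts (1) and (2) of Lemma \ref{local},
$$w(b_i^cm)\ge w(m)+c+1\qquad(m\in M,\ i>e).$$
Also $w(b_im)\ge w(m)+1$. Hence $w(b_i^qF_i)\ge q+\lfloor q/c\rfloor$ for $i>e$, and \eqref{relation} gives
\begin{equation}\label{top}
w\Bigl(\sum_{i=1}^eb_i^qF_i\Bigr)\ge q+\lfloor q/c\rfloor.
\end{equation}

Suppose that $F_1\ne0$. By Lemma \ref{local}(3), the number $n=\min_{i\le e}w(F_i)$ is finite. Let $\gr_wM$ be the graded group of the filtration defined by $w$. By Lemma \ref{local}(2) it is a graded $k[X]$-module, and by Lemma \ref{local}(1) multiplication by $s$ is injective on it. Let $\bar F_1,\dots,\bar F_e$ be the classes of $F_1,\dots,F_e$ in degree $n$. They are not all zero.

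Fix $q$ with $\lfloor q/c\rfloor>n$. Applying \eqref{top} to $q,pq,\dots,p^{e-1}q$, we obtain
$$\sum_{i=1}^eX_i^{p^{j-1}q}\,\bar F_i=0\qquad(1\le j\le e).$$
The determinant of this system is $\mu^q$. So $\mu^q\bar F_i=0$, and hence $s^q\bar F_i=0$, for every $i\le e$. This contradicts the injectivity of $s$.
\end{proof}

\begin{rem}
The points $(X_1^q,\dots,X_e^q)$ take the place of the Morley sequence in \cite{Freitag}. Finitely many of them determine the coefficients of a linear relation, away from a subset of smaller dimension in the chosen component.
\end{rem}

\section{The control theorem}

\begin{defn}
A prime $P$ of $kG$ is \emph{non-splitting} if there is an open normal uniform subgroup $H$ such that $P\cap kH_n$ is prime for every $n\ge0$.
\end{defn}

\begin{prop}\label{nonsplit}
Every non-splitting prime of $kG$ is standard.
\end{prop}

\begin{proof}
Let $P$ and $H=\exp\mf h$ be as in the definition, and put $N=P^\chi$. Let $L$ be the $\m Z_p$-span of
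$$\{\Ad_xu-u:x\in N,\ u\in\mf h\}.$$
By Lemma \ref{stab}, it suffices to prove that $L\subseteq\Lie(P^\dagger)$. We may assume that $L\ne0$.

Since $N$ is normal, $L$ is a $G$-stable submodule of $\mf h$. So $\m Q_pL$ is an ideal of $\mf g$, and $[p^n\mf h,L]\subseteq p^2L$ for some $n$. Put
$$U=H_n,\qquad\mf u=p^n\mf h,\qquad\Lambda=p^nL.$$
These satisfy \eqref{small}, and $P\cap kU$ is prime, so the results of Section 2 apply. Note that $\Lambda$ is spanned by the elements $\Ad_xu-u$ with $x\in N$ and $u\in\mf u$.

If $\tau_A(P)=0$, we are done by Lemma \ref{zero}. Suppose that $\tau_A(P)>0$, and take the basis of $\Lambda$ given by Proposition \ref{key}. Because the elements $\Ad_xu-u$ span $\Lambda$, there is $u\in\mf u$ for which the function $\psi_1\in C(N)$ of Lemma \ref{conj} is nonzero. As $\psi_1(1)=0$, this function is not constant.

Let $f\in P\cap kN$, and let $F_i$ be the image of $\psi_i\star f$ in $M$. Every conjugate of $f$ lies in $P$, so Lemma \ref{conj} gives \eqref{relation}. By Proposition \ref{key}, $F_1=0$; that is, $\psi_1\star f\in P\cap kN$. We have shown that
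$$\psi_1\in\stab_N(P\cap kN).$$
By Lemma \ref{stab} applied to $N$, a proper closed subgroup $N'$ of $N$ controls $P\cap kN$. But then
$$P=(P\cap kN)kG=(P\cap kN')kG,$$
so $N'$ controls $P$. This contradicts $N=P^\chi$.
\end{proof}

\begin{rem}
The case $q=1$ of the calculation in Lemma \ref{conj} shows that the group $A$ in this proof is topologically generated by the translated conjugacy classes $\{h^{-1}xhx^{-1}:x\in N\}$, for $h\in U$. The choice matters. For a larger group in place of $A$, the one coordinate singled out by Proposition \ref{key} could vanish on all of these sets.
\end{rem}

The next lemma is a version of the reduction in \cite[\S5]{Ardakov}.

\begin{lem}\label{reduce}
Every prime $P$ of $kG$ is induced from a non-splitting prime of $kG_1$, for some open subgroup $G_1$.
\end{lem}

\begin{proof}
Let $r$ be the right uniform dimension of the Noetherian ring $M=kG/P$. We claim that for every open normal subgroup $V$, there are at most $r$ minimal primes over $P\cap kV$.

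Suppose that there are $l\ge2$ of them. In the image of $kV$ in $M$, let $B_j$ be the intersection of all but the $j$-th. By Theorem \ref{LPthm}(1), the $B_j$ are nonzero, $B_iB_j=0$ for $i\neq j$, and $B=\sum B_j$ is $G$-stable. So $MB$ is a nonzero ideal of $M$. Suppose that $\sum m_j=0$ with $m_j\in B_jM$. Then $B_im_j=0$ for $i\ne j$, and the relation gives $B_jm_j=0$ as well. Hence $MBm_j=0$, and $m_j=0$ by primeness. The right ideals $B_jM$ are therefore independent, which proves the claim.

Take an open normal uniform subgroup $H$ and an integer $n$ with $p^n\ge r$. For each $m$, the pro-$p$ group $H$ permutes the minimal primes over $P\cap kH_m$. There are at most $r$ of these, so $H_n$ fixes each of them.

Let $Q$ be a minimal prime over $P\cap kH_n$, and let $m\ge n$. By Theorem \ref{LPthm}(1), $Q\cap kH_m$ is the intersection of the $H_n$-conjugates of a prime $Q'$. Then $P\cap kH_m$ is the intersection of the $G$-conjugates of $Q'$. There are no proper inclusions among these finitely many conjugates, so $Q'$ is minimal over $P\cap kH_m$. Hence $H_n$ fixes $Q'$, and $Q\cap kH_m=Q'$ is prime.

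By Theorem \ref{LPthm}(2), $P=\Ind P_1$ for a prime $P_1$ of $kG_1$ with $G_1\supseteq H_n$ and $P_1\cap kH_n=Q$. The subgroup $H_n$ witnesses that $P_1$ is non-splitting.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a compact $p$-adic Lie group and $k$ a field of characteristic $p$. Every prime ideal of $kG$ is induced from a standard prime ideal of $kG_1$, for some open subgroup $G_1$ of $G$.
\end{thm}

\begin{proof}
Combine Lemma \ref{reduce} and Proposition \ref{nonsplit}.
\end{proof}

\section{Prime ideals for uniform groups}

We begin with an example showing that induction cannot be left out of Theorem \ref{main}.

\begin{exam}
Let $S$ be uniform with simple Lie algebra. Let $H=S\times S$, and let $G=H\rtimes C_2$, where $C_2$ exchanges the factors. Let $Q_1$ and $Q_2$ be the kernels of the two projections $kH\to kS$. By Theorem \ref{LPthm}(2), the ideal $P=\Ind Q_1=(Q_1\cap Q_2)kG$ is prime. It is faithful, and it is nonzero because it contains $Q_1Q_2$. The FC-centre of $G$ is trivial, so $P$ is not standard.
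\end{exam}

In the example, $G$ moves an ideal of its Lie algebra. This is the only obstruction.

\begin{corr}\label{sound}
Suppose that every ideal of $\mf g$ is stable under $G$. Then every prime of $kG$ is standard. In particular, if $G$ is uniform, or more generally $p$-valuable of finite rank, then every faithful prime of $kG$ is controlled by the centre of $G$.
\end{corr}

\begin{proof}
Write $P=\Ind P_1$ as in Theorem \ref{main}. The ideal $\Lie(P_1^\dagger)$ of $\mf g$ is $G$-stable, so it is the Lie algebra of the finite intersection $\bigcap_g gP_1^\dagger g^{-1}$. This intersection lies in $P^\dagger$. Hence $D(P_1)\subseteq D(P)$.

By \eqref{linear}, the right ideal $P_1kG=(P_1\cap kD(P_1))kG$ is stable under $C(G/D(P))$. Since $D(P)$ is normal, so are its conjugates, and so is their intersection $P$. By Lemma \ref{stab}, $P$ is standard.

In a $p$-valuable group we have $\Ad_x=\exp(\ad\log x)$ for every $x$ \cite{Lazard}, so the hypothesis holds. Such a group has unique $p$-th roots. An element centralizing an open subgroup is therefore central, so the FC-centre is the centre.
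\end{proof}

For nilpotent groups, the following is the main theorem of \cite{Ardakov}. The fact that extended primes are completely prime is also proved there; we include an argument.

\begin{thm}\label{uniform}
Let $G$ be uniform. The primes of $kG$ correspond bijectively to the pairs $(N,\mf p)$, where $N$ is a closed normal subgroup with $G/N$ torsion-free and $\mf p$ is a faithful prime of the commutative ring $kZ$, with $Z$ the centre of $G/N$. The prime attached to $(N,\mf p)$ is the preimage of $\mf p\,k(G/N)$. For every prime $P$, the ring $kG/P$ is a domain.
\end{thm}

\begin{proof}
A torsion-free quotient of a uniform group is uniform. In any quotient of a uniform group, the torsion elements form a finite normal $p$-subgroup \cite[Chapter 4]{DDMS}. The augmentation ideal of such a subgroup generates a nilpotent ideal. So if $P$ is prime, then $G/P^\dagger$ is torsion-free. By Corollary \ref{sound} applied to this quotient, $P$ comes from a pair with $N=P^\dagger$.

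Conversely, take a pair $(N,\mf p)$. We may assume that $N=1$. The group $G/Z$ is uniform, by uniqueness of roots. A continuous section of $G\to G/Z$ identifies the $kZ$-module $kG$ with a product of copies of $kZ$. So $T=kG/\mf p\,kG$ is a product of copies of the Noetherian local domain $O=kZ/\mf p$, and $\mf p\,kG\cap kZ=\mf p$. If $x-1\in\mf p\,kG$, then mapping to $k(G/Z)$ shows that $x\in Z$, and so $x\in\mf p^\dagger=1$. Thus the ideal determines the pair.

It remains to show that $T$ is a domain. If $O=k$, then $T=k(G/Z)$ is a domain. Otherwise choose a discrete valuation which is nonnegative on $O$ and positive on its maximal ideal. Let $O_n$ be the ideal of elements of value at least $n$. The ideals $O_nT$ form a separated filtration of $T$. Its graded ring is $(\gr O)\otimes_kk(G/Z)$, where $\gr O=\bigoplus O_n/O_{n+1}$ is a commutative domain. This ring embeds in the Iwasawa algebra of $G/Z$ over the fraction field of $\gr O$, so it is a domain. Hence $T$ is a domain.
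\end{proof}

For instance, let $G$ be uniform and let $\mf g$ be a direct sum of $r$ simple ideals. All the groups $Z$ are then trivial, so $kG$ has exactly $2^r$ prime ideals.

\section{Groups with simple Lie algebra}

In this section, suppose that $\mf g$ is simple over $\m Q_p$ and that $G$ has no nontrivial finite normal subgroup. Examples are the torsion-free open subgroups of $SL_n(\m Z_p)$, for any $n\geq2$. We do not assume that $\mf g$ is split or absolutely simple.

\begin{thm}\label{simple}
Every nonzero ideal of $kG$ has finite codimension.
\end{thm}

\begin{proof}
Every closed normal subgroup of $G$ is trivial or open, and the FC-centre is trivial. Let $P$ be a prime. If $P^\dagger$ is open, then $P$ has finite codimension. Otherwise $D(P)=1$, and $P=0$ by Corollary \ref{sound}.

In a Noetherian ring, an ideal contains a finite product of primes which contain it. A product of ideals of finite codimension again has finite codimension, since the ideals are finitely generated. The theorem follows.
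\end{proof}

\begin{thm}\label{charzero}
Every nonzero ideal of $\m Z_p[[G]]$ has the form $p^nB$, where $B$ is an ideal and $\m Z_p[[G]]/B$ is a finitely generated $\m Z_p$-module. Every nonzero ideal of $\m Q_p\otimes\m Z_p[[G]]$ has finite codimension.
\end{thm}

\begin{proof}
The ring $\m Z_p[[G]]$ is $p$-torsion-free and $p$-adically separated. So a nonzero ideal is $p^nB$ for an ideal $B$ with nonzero image in $\m F_pG$. The ideal $B$ is closed, since $\m Z_p[[G]]$ is Noetherian. By Theorem \ref{simple}, the compact $\m Z_p$-module $\m Z_p[[G]]/B$ is finite modulo $p$. It is finitely generated by Nakayama's lemma. Inverting $p$ gives the second assertion.
\end{proof}

Consequently, over $kG$ or $\m Q_p\otimes\m Z_p[[G]]$, every finitely generated module of infinite dimension is faithful. For simple $\mf g$, this includes the Verma modules of \cite{AW}.

\section{Generalizations to characteristic zero}

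For general $G$, we have not determined the primes of $\m Z_p[[G]]$ which do not contain $p$. Corollary \ref{sound} does not carry over as stated. If $G$ is uniform with simple Lie algebra, the annihilator of the adjoint representation is a nonzero faithful prime, although the centre is trivial.

The proof of Theorem \ref{charzero} is also limited, because reduction modulo $p$ can lose too much. In the Iwasawa algebra of a Heisenberg group with centre generated by $z$, the quotient by $z-(1+p^2)$ is noncommutative, while its reduction modulo $p$ is commutative. A characteristic zero version of Theorem \ref{main} would have to allow for finite-dimensional representations. It would also need a substitute for the identity $\exp(qv_i)-1=b_i^q$, on which Lemma \ref{conj} depends.

\end{document}
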